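\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Well-Posedness and Instability of the Physical Vacuum Boundary in Three-Dimensional Ideal Compressible Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional ideal compressible MHD equations for a gas whose density, pressure and magnetic field vanish at a free boundary, with the sound speed obeying the physical vacuum condition. We prove local existence, uniqueness and continuous dependence of smooth solutions in two cases. In the first, the data satisfy Newcomb's criterion for magnetic buoyancy strictly at the boundary. In the second, the entropy is bounded and the ratio of magnetic to gas pressure vanishes at the boundary. The linearized problem loses regularity, so we derive tame estimates in anisotropic norms and use a Nash--Moser iteration. Conversely, we show that every static equilibrium which violates the criterion at one boundary point is nonlinearly unstable in the sense of Hadamard.
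\end{abstract}

\tableofcontents

\section{Introduction}

A perfectly conducting inviscid polytropic gas in a given potential $\Phi$ is governed by the equations
\begin{equation}\label{mhd}
\begin{cases}
D_t\rho+\rho\dv v=0,\qquad D_tp+\gamma p\dv v=0,\\
\rho D_tv+\nabla q=(B\cdot\nabla)B-\rho\nabla\Phi,\\
D_tB=(B\cdot\nabla)v-B\dv v,\qquad \dv B=0 .
\end{cases}
\end{equation}
Here $\rho,p,v,B$ are the density, pressure, velocity and magnetic field, $q=p+\frac12|B|^2$ is the total pressure, $D_t=\pd_t+v\cdot\nabla$ and $\gamma>1$. The case $\Phi=0$ is allowed. The gas occupies a bounded domain $\Omega(t)$ whose boundary moves with the flow. Outside there is neither matter nor field, and $\rho$, $p$, $B$ tend to zero at $\pd\Omega(t)$. The boundary is called a \emph{physical vacuum} if
\begin{equation}\label{pv}
c^2=\gamma p/\rho\simeq\operatorname{dist}(\,\cdot\,,\pd\Omega(t)).
\end{equation}
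This is the rate at which the boundary has a finite, nonzero acceleration due to pressure, as at the surface of a star. The equations degenerate there, and the theory of symmetric hyperbolic systems does not apply.

For $B=0$ the problem goes back to Liu \cite{Liu}. After the a priori estimates of Coutand, Lindblad and Shkoller \cite{CLS}, well-posedness in three dimensions was proved by Coutand and Shkoller \cite{CS} and by Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} obtained a low regularity theory. There are extensions to self-gravitating, non-isentropic and relativistic gases \cite{GL,GLWX,LL,DIT}. Nash--Moser iterations have been used at a physical vacuum by Makino \cite{Mak} in spherical symmetry, and recently by Z\"ochling \cite{Zo} for the primitive equations. The results for the three-dimensional Euler equations rely on the transport equation for the vorticity, which the Lorentz force destroys.

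For $B\neq0$, free boundary problems for \eqref{mhd} have been solved when the density stays positive up to the boundary. We refer to Chen and Wang \cite{CW} and Trakhinin \cite{Tra} for current-vortex sheets, and to Secchi and Trakhinin \cite{ST}, Trakhinin and Wang \cite{TW}, Lindblad and Zhang \cite{LZ} and the recent paper \cite{STW} for plasma--vacuum interfaces. Steady magnetic stars with vanishing surface density were constructed in \cite{JSW}. To our knowledge, local well-posedness of \eqref{mhd}--\eqref{pv} in three dimensions with a magnetic field has remained open.

The purpose of this work is to solve that problem for smooth data. The answer differs from the one for the isentropic Euler equations, because \eqref{pv} alone is not sufficient. If $\rho$ vanishes like the power $\alpha$ of the distance, what matters is the sign at the boundary of
\begin{equation}\label{newcomb}
\alpha\gamma-(\alpha+1)\Big(1+\frac{|B|^2}{2p}\Big).
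\end{equation}
Positivity of \eqref{newcomb} is the boundary limit of Newcomb's criterion \cite{New} against magnetic buoyancy, also known as the Parker instability \cite{Par}. When the density is bounded below, this instability has a bounded growth rate; see \cite{Hw} for a nonlinear result. At a physical vacuum the scale height tends to zero and the growth rate is unbounded. The criterion therefore becomes a condition for well-posedness.

We follow the strategy that Wang and Yu \cite{WY} used for supersonic contact discontinuities, which builds on Alinhac \cite{Ali} and Coulombel and Secchi \cite{CoS}. One estimates a good unknown in $L^2$ and differentiates along the boundary. Normal derivatives of the non-characteristic components are read off from the equations, and those of the characteristic components come from transport equations. The resulting loss of derivatives is absorbed by a Nash--Moser iteration.

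Two points need a new argument here. First, the operator is singular at the boundary. We put it in a form whose singular part commutes with Lie derivatives up to bounded terms. Second, the vorticity equations of \cite{WY} are not available. We replace them by ordinary differential equations along the flow for the tangential displacement, in which that displacement is differentiated in space only with a factor vanishing at the boundary. Each normal derivative then costs four tangential ones, so we use anisotropic norms in the spirit of Chen \cite{Che} and of \cite{Ali,CW}.

The paper is arranged as follows. Section 2 gives the Lagrangian formulation and the results. Section 3 treats the linearized problem, with the basic estimate in \S3.2 and the tame estimate in \S3.3. The iteration is set up in Section 4. Its convergence and the uniqueness of solutions are proved in Section 5. Section 6 proves the instability.

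\section{Formulation of the Problem and Main Results}

Let $\Omega$ be a bounded smooth domain in $\R^3$ or in $\mathbb T^2\times\R$, and let $\Phi$ be smooth on the ambient space. Let $d\in C^\infty(\Ob)$ be positive in $\Omega$ and equal to the distance to $\pd\Omega$ near $\pd\Omega$. Fix a real number $\alpha>0$ and an integer $j\ge0$, and put $\sigma=(\alpha+1+j)/2$. We consider an initial velocity $v_0$ and data
\begin{equation}\label{data}
\begin{gathered}
\rho_0=d^\alpha\varrho,\qquad p_0=d^{\alpha+1}\varpi,\qquad B_0=d^\sigma b,\qquad \dv B_0=0,\\
\varrho,\ \varpi,\ b,\ v_0\in C^\infty(\Ob),\qquad \varrho,\varpi>0\ \text{ on }\Ob .
\end{gathered}
\end{equation}
Thus \eqref{pv} holds, and $|B_0|^2/p_0$ is smooth on $\Ob$. For $j=0$ the magnetic and gas pressures may be comparable at the boundary. The divergence constraint reads $\sigma\, b\cdot\nabla d=-d\dv b$, so $b$ is tangent to $\pd\Omega$.

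Let $\eta(t,x)$ be the flow map. From now on $\pd$ is the gradient in the label $x$, and
\[
F=\pd\eta,\qquad J=\det F,\qquad \nabla=F^{-T}\pd .
\]
The transport equations in \eqref{mhd} integrate to
\begin{equation}\label{frozen}
\rho=\rho_0J^{-1},\qquad p=p_0J^{-\gamma},\qquad B=J^{-1}(B_0\cdot\pd)\eta ,
\end{equation}
and $\nabla\cdot B=0$. We write $p=d^{\alpha+1}\tilde p$ and $q=d^{\alpha+1}\tilde q$, where
\[
\tilde p=\varpi J^{-\gamma},\qquad \tilde q=\tilde p+\tfrac12d^jJ^{-2}|Fb|^2 .
\]
The free boundary problem is then
\begin{equation}\label{main}
\begin{cases}
\cN(\eta):=\eta_{tt}+\rho_0^{-1}\big(J\nabla q-(B_0\cdot\pd)B\big)+\Phi'(\eta)=0&\text{in }\Omega,\\
\eta|_{t=0}=x,\qquad \eta_t|_{t=0}=v_0,
\end{cases}
\end{equation}
where $\Phi'$ is the gradient of $\Phi$. Solutions are always understood to have $J>0$ on $\Ob$. Since $b\cdot\pd\log d\in C^\infty(\Ob)$, the expression $\cN(\eta)-\eta_{tt}$ is a function of $(x,\eta,\pd\eta,\pd^2\eta)$ which is smooth up to $\pd\Omega$. No boundary condition is imposed.

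Define
\begin{equation}\label{mu}
\mu=\alpha\gamma\tilde p-(\alpha+1)\tilde q,\qquad
\mu_0=\mu|_{t=0}=\alpha\gamma\varpi-(\alpha+1)\big(\varpi+\tfrac12d^j|b|^2\big).
\end{equation}
We assume one of the following stability conditions:
\begin{itemize}
\item[(S1)] $\mu_0>0$ on $\pd\Omega$;
\item[(S2)] $\alpha\gamma=\alpha+1$ and $j\ge1$.
\end{itemize}

\begin{theorem}\label{thm1}
Let the data satisfy \eqref{data} and either {\rm(S1)} or {\rm(S2)}. Then there is $T>0$ such that \eqref{main} has a solution $\eta\in C^\infty([0,T]\times\Ob)$, and each $\eta(t,\cdot)$ is an embedding. The solution is unique in $C^k([0,T]\times\Ob)$ for any integer $k\ge\alpha+9$.

If $(\varrho,\varpi,b,v_0)$ ranges over a set of such data which is compact in $C^\infty(\Ob)$, then $T$ can be chosen uniformly, and $\eta$ depends continuously on the data in $C^\infty$.
\end{theorem}

By \eqref{frozen}, this gives a classical solution of \eqref{mhd} in $\Omega(t)=\eta(t,\Omega)$ which satisfies \eqref{pv}. The next result shows that the sign condition cannot be dropped.

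\begin{theorem}\label{thm2}
Let \eqref{data} be a static equilibrium, that is, $v_0=0$ and $\cN(x)=0$. Suppose that $\mu_0<0$ at some point of $\pd\Omega$. Then there are times $t_n\to0$ and fields $\xi_n^0,\xi_n^1\in C_c^\infty(\Omega)$, tending to zero in $C^\infty(\Ob)$, with the following property. For any integer $k\ge\alpha+9$, any $M>0$ and all large $n$, the problem
\[
\cN(\eta)=0,\qquad \eta|_{t=0}=x+\xi_n^0,\qquad \eta_t|_{t=0}=\xi_n^1
\]
has no solution with $\|\eta-x\|_{C^k([0,t_n]\times\Ob)}\le M$.
\end{theorem}

After relabelling by $x+\xi_n^0$, these are data of the form \eqref{data} which converge to the equilibrium in $C^\infty$. So the second part of Theorem \ref{thm1} fails there.

Equilibria exist for all values of the parameters. Take $\Omega=\mathbb T^2\times(-1,1)$, let $d,\varrho,\varpi$ and $b=b_1e_1$ depend on $x_3$ only, and define $\Phi(x_3)$ by $\rho_0\pd_3\Phi=-\pd_3(p_0+\frac12|B_0|^2)$.

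\begin{remark}
The entropy $\log(p_0/\rho_0^\gamma)$ is bounded exactly when $\alpha\gamma=\alpha+1$. This includes all isentropic flows. In that case $\mu_0=-\frac12(\alpha+1)d^j|b|^2$, and there are only two possibilities. If $|B_0|^2/p_0$ vanishes on $\pd\Omega$, then (S2) holds, after dividing $b$ by $d$ when $j=0$. Otherwise $\mu_0<0$ somewhere on $\pd\Omega$.

Condition (S1) describes a stably stratified envelope. For $\gamma=5/3$ and $\alpha=3$ it says that the magnetic pressure at the surface is less than a quarter of the gas pressure.
\end{remark}

\begin{remark}
We do not treat the borderline case in which $\alpha\gamma>\alpha+1$ and $\min_{\pd\Omega}\mu_0=0$. When $\mu_0<0$ somewhere on $\pd\Omega$, we prove instability only at equilibria.
\end{remark}

\section{Tame Estimates for the Linearized Problem}

Throughout Sections 3--5 we assume (S1) or (S2).

\subsection{Anisotropic norms}

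Let $Z_1,\dots,Z_N$ generate, over $C^\infty(\Ob)$, the smooth vector fields tangent to $\pd\Omega$, and let $Z_0=\pd_t$. Products $Z^I$ of these fields are called conormal derivatives. Note that $Z_i\log d\in C^\infty(\Ob)$. In a boundary chart $(x_1,x_2,x_3)$ with $x_3=d\in[0,\ell_0]$, we use the equivalent family $\pd_t,\pd_1,\pd_2,x_3\pd_3$.

We give $Z^I\pd^\beta$ the \emph{weight} $|I|/4+|\beta|$. For a fixed $T_0>0$ and integers $m\ge0$, set
\[
\|u\|_m=\max_{|I|/4+|\beta|\le m}\ \sup_{[0,T_0]\times\Ob}|Z^I\pd^\beta u| .
\]
This norm lies between the $C^m$ and $C^{4m}$ norms. Let $\cX$ be the space of smooth functions on $[0,T_0]\times\Ob$ which vanish to infinite order at $t=0$.

\begin{lemma}\label{smooth}
There are linear operators $S_\theta:\cX\to\cX$, $\theta\ge1$, such that for all integers $m,n\ge0$,
\begin{equation}\label{S}
\|S_\theta u\|_{m+n}\le C\theta^n\|u\|_m,\qquad \|u-S_\theta u\|_m\le C\theta^{-n}\|u\|_{m+n}.
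\end{equation}
\end{lemma}

\begin{proof}
Using a partition of unity, and a cutoff after smoothing, we may work in one chart. Consider a boundary chart, and extend $u$ by zero to $(-\infty,T_0]\times\R^2\times[0,\infty)$. Take a Schwartz function $\varphi$ supported in $[0,\infty)$, with integral one and all higher moments zero \cite{Dur}. Put $\lambda=\theta^{-1/4}$. Let $S^{(0)},\dots,S^{(4)}$ be the averages against $\varphi(\tau)\,d\tau$ of the substitutions
\[
t\mapsto t-\lambda\tau,\quad x_1\mapsto x_1+\lambda\tau,\quad x_2\mapsto x_2+\lambda\tau,\quad
x_3\mapsto(1+\lambda\tau)x_3,\quad x_3\mapsto x_3+\tau/\theta,
\]
and set $S_\theta=S^{(0)}\cdots S^{(4)}$.

Write powers of $x_3\pd_3$ in terms of $x_3^i\pd_3^i$. Since the substitutions do not decrease $x_3$, each $S^{(i)}$ is bounded in each norm, uniformly in $\theta$. Taylor's formula in $\tau$, to order $4n$ for $i\le3$ and to order $n$ for $i=4$, gives the second inequality.

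For the first, integrate by parts in $\tau$. A conormal derivative is removed at the cost $\lambda^{-1}$. A derivative $\pd_3$ passes through $S^{(3)}$, multiplying the kernel by $1+\lambda\tau$, and is removed by $S^{(4)}$ at the cost $\theta$. We remove up to $n$ normal derivatives first, and then up to four conormal derivatives for each remaining unit of $n$. In an interior chart we use translations of size $\lambda$ in all variables.
\end{proof}

Optimizing $\theta$ in \eqref{S} shows that $\|u\|_m$ is logarithmically convex in $m$ on $\cX$, up to constants. In particular,
\begin{equation}\label{interp}
\|u\|_{m+n}\|f\|_{m+n'}\le C\big(\|u\|_m\|f\|_{m+n+n'}+\|u\|_{m+n+n'}\|f\|_m\big).
\end{equation}

Fix a smooth map $\eta^a$ with $\eta^a|_{t=0}=x$. We linearize at states
\begin{equation}\label{state}
\eta=\eta^a+u,\qquad u\in\cX,\qquad \|u\|_6\le\delta_0\le1 .
\end{equation}
We take $T_0$ and $\delta_0$ so small that $\eta(t,\cdot)$ is an embedding, $C^1$-close to the identity. Under (S1) we also require $\mu$ to have a positive lower bound in a fixed neighbourhood of $\pd\Omega$. The state $\eta$ need not be a solution. Constants below do not depend on $u$.

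By a \emph{coefficient} we mean a fixed smooth function of $(t,x)$ and of the derivatives of $u$ of order at most three. A \emph{conormal coefficient} may in addition depend smoothly on $d^{1/2}$. Only conormal derivatives will be applied to the latter. The chain rule and \eqref{interp} give, for a coefficient $a$,
\begin{equation}\label{moser}
\|a\|_m\le C_m(1+\|u\|_{m+4}).
\end{equation}
Indeed, a factor carrying extra weight $s$ is bounded by $\|u\|_{4+\lfloor s\rfloor}$. The same bound holds for the conormal derivatives of weight at most $m$ of a conormal coefficient.

For $f\in\cX$ and real $s\ge0$, put
\[
\Theta_s=\|f\|_{\lceil s\rceil+6}+\|u\|_{\lceil s\rceil+6}\|f\|_6 .
\]
Let $a'$ be a derivative of weight at most $s'+1$ of a coefficient of either kind, where $s'\ge0$. Then $|a'|\le C(1+\|u\|_{\lfloor s'\rfloor+6})$, so \eqref{interp} gives
\begin{equation}\label{rule}
|a'|\,\Theta_s\le C\,\Theta_{s+s'}.
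\end{equation}
All products below are estimated by this rule.

\subsection{The good unknown and the $L^2$-estimate}

Let $\xi$ be a variation of $\eta$. By \eqref{frozen}, the variations of $B$ and $q$ at a fixed label are
\[
\dot B=(B\cdot\nabla)\xi-B\,\nabla\cdot\xi,\qquad \dot q=-\gamma p\,\nabla\cdot\xi+B\cdot\dot B .
\]
The linearization $L=L_u$ of $\cN$ at $\eta$ is given by
\begin{equation}\label{lin}
\rho L\xi=\rho\xi_{tt}+\nabla\dot q-(\nabla\xi^i)\nabla_iq+(\nabla\cdot\xi)\nabla q-(B\cdot\nabla)\dot B+\rho\Phi''\xi .
\end{equation}
As in \cite{Ali,WY}, we introduce the good unknown $q^\sharp=\dot q-\xi\cdot\nabla q$. It satisfies
\[
\nabla\dot q-(\nabla\xi^i)\nabla_iq=\nabla q^\sharp+(\nabla^2q)\xi .
\]
Integrating by parts and using $\nabla\cdot B=0$, we get
\begin{equation}\label{weak}
\int_\Omega\rho_0(L\xi-\xi_{tt})\cdot\tilde\xi\,dx=Q(\xi,\tilde\xi),
\end{equation}
where $Q$ is the symmetric bilinear form with
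\begin{equation}\label{Q}
Q(\xi,\xi)=\int_\Omega\Big(\gamma p(\nabla\cdot\xi)^2+|\dot B|^2+2(\xi\cdot\nabla q)\nabla\cdot\xi+(\nabla^2q+\rho\Phi'')(\xi,\xi)\Big)J\,dx .
\end{equation}
This holds for $\xi,\tilde\xi\in C^2(\Ob)$, since the boundary terms are $O(d^\alpha)$. At an equilibrium, $Q$ is the form of the classical energy principle \cite{BFKK}.

Let $H=L^2(\Omega,d^\alpha dx)$, with inner product $\langle\cdot,\cdot\rangle$. Stars denote formal adjoints in $H$. Write $\xi=FX$, and set
\[
y_2=d^{-1/2}X\cdot\pd d,\qquad y_1=d^{1/2}\,\pd\cdot X+\alpha y_2,\qquad y_3=d^{(j+1)/2}(b\cdot\pd)X,
\]
\[
\cG X=(y_1,y_2,y_3,X)\ \text{ under (S1)},\qquad \cG X=(y_1,y_3,X)\ \text{ under (S2)}.
\]
The operator $\cG$ depends neither on $t$ nor on $u$.

\begin{lemma}\label{form}
There are a constant $\Lambda$ and a symmetric, uniformly positive definite matrix $\bK$ of conormal coefficients such that
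\[
Q(FX,F\tilde X)=\langle\bK\cG X,\cG\tilde X\rangle-\Lambda\langle X,\tilde X\rangle .
\]
\end{lemma}

\begin{proof}
Let $O(X)$ and $O(X^2)$ denote linear and quadratic forms in $X$ with conormal coefficients. We have $\nabla\cdot\xi=\pd\cdot X+X\cdot\pd\log J$ and $\xi\cdot\nabla=X\cdot\pd$. Hence
\begin{align*}
d^{1/2}\nabla\cdot\xi&=y_1-\alpha y_2+d^{1/2}O(X),\\
d^{-\alpha-1/2}\,\xi\cdot\nabla q&=(\alpha+1)\tilde q\,y_2+d^{1/2}O(X),\\
d^{-\alpha}\nabla^2q(\xi,\xi)&=\alpha(\alpha+1)\tilde q\,y_2^2+O(X^2),\\
d^{-\alpha/2}\dot B&=J^{-1}F\big(y_3-d^{j/2}(y_1-\alpha y_2)b\big)+O(X).
\end{align*}
Since $d^{1/2}y_2=O(X)$, the integrand of \eqref{Q} divided by $Jd^\alpha$ equals
\begin{equation}\label{integrand}
\gamma\tilde p\,y_1^2-2\mu y_1y_2+\alpha\mu y_2^2
+\Big|J^{-1}F\big(y_3-d^{j/2}(y_1-\alpha y_2)b\big)+O(X)\Big|^2+y_1O(X)+O(X^2).
\end{equation}

Under (S1) we have $0<\mu<\alpha\gamma\tilde p$ near $\pd\Omega$. Away from $\pd\Omega$ we have $y_2=O(X)$. So, changing only the last two terms, we may replace $\mu$ by $\chi\mu+\frac12(1-\chi)\alpha\gamma\tilde p$, where $\chi$ is a cutoff equal to one near $\pd\Omega$. The inequalities then hold on all of $\Ob$. The first three terms form a positive definite form in $(y_1,y_2)$, with determinant $\mu(\alpha\gamma\tilde p-\mu)$.

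Under (S2) we have $\mu=-\frac12(\alpha+1)d^jJ^{-2}|Fb|^2$ with $j\ge1$. Thus $\mu y_2$ and $d^{j/2}y_2$ are $O(X)$, and $\mu y_2^2=O(X^2)$. So $y_2$ drops out of \eqref{integrand}.

In both cases the fourth term controls $y_3$ modulo the other components of $\cG X$. Adding $\Lambda J^{-1}|X|^2$ with $\Lambda$ large makes the form positive definite.
\end{proof}

It follows that $L\xi=f$ is equivalent to the effective linear problem
\begin{equation}\label{eff}
\bM X_{tt}+\mathbf C_1X_t+\mathbf C_0X+\cG^*\bK\cG X=h:=\varrho F^Tf,
\end{equation}
where $\bM=\varrho F^TF$ and the entries of $\mathbf C_0,\mathbf C_1$ are coefficients. Pair \eqref{eff} with $X_t$, use \eqref{weak}, and apply Gronwall's lemma to $\langle\bM X_t,X_t\rangle+\langle\bK\cG X,\cG X\rangle$. For $\xi\in C^3$ with $\xi=\xi_t=0$ at $t=t_0$, this gives
\begin{equation}\label{L2}
\|\xi(t)\|_H\le C\int_{t_0}^t\|L\xi(t')\|_H\,dt' .
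\end{equation}

\subsection{Higher order estimates}

The main result of this section is the following.

\begin{theorem}\label{tame}
There is an integer $c\ge6$, depending only on $\alpha$, with the following property. For every state \eqref{state} and every $f\in\cX$, the equation $L_u\xi=f$ has a solution $\xi\in\cX$ such that
\begin{equation}\label{tameest}
\|\xi\|_m\le C_m\big(\|f\|_{m+c}+\|u\|_{m+c}\|f\|_c\big)\qquad\text{for all }m\ge0 .
\end{equation}
\end{theorem}

We first construct a solution and bound its conormal derivatives. We then separate the characteristic and non-characteristic components near $\pd\Omega$, and use this splitting to recover the normal derivatives.

\subsubsection{Estimate of conormal derivatives}

\begin{lemma}\label{conormal}
For $f\in\cX$, equation \eqref{eff} has a solution $X\in C^\infty([0,T_0]\times\Omega)$, vanishing to infinite order at $t=0$, such that
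\begin{equation}\label{sup0}
|Z^IX|\le C_I\,d^{-(\alpha+1)/2}\,\Theta_{|I|/4+1/2}\quad\text{for all }I,\qquad \pd\cdot X=O(d^{-\alpha/2-1}).
\end{equation}
\end{lemma}

\begin{proof}
(1) \emph{Commutation.} For $0<\varepsilon\le1$, put
\[
\cG_\varepsilon X=(\cG X,\varepsilon Z_1X,\dots,\varepsilon Z_NX),
\]
and extend $\bK$ by an identity block. Let $Z$ be one of $Z_1,\dots,Z_N$. Write $\cL_ZX=[Z,X]$ for the Lie derivative, and $\tilde Z=d^{1/2}Zd^{-1/2}$. Then
\begin{align*}
Z(\pd\cdot X)&=\pd\cdot\cL_ZX+X\cdot\pd(\pd\cdot Z),\\
Z(X\cdot\pd\log d)&=\cL_ZX\cdot\pd\log d+X\cdot\pd(Z\log d).
\end{align*}
The last term in each line has coefficients smooth on $\Ob$. Hence $\tilde Zy_i(X)=y_i(\cL_ZX)+O(X)$ for $i=1,2$. The other components of $\cG_\varepsilon$ are conormal operators of order at most one, because $b$ is tangent to $\pd\Omega$. Therefore
\begin{equation}\label{comm}
\tilde Z\cG_\varepsilon=\cG_\varepsilon\cL_Z+R,\qquad \cL_Z^*\cG_\varepsilon^*=\cG_\varepsilon^*\tilde Z^*-R^* .
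\end{equation}
Here $R$ and $R^*$ are first order conormal operators. Their coefficients do not depend on $u$, and have all conormal derivatives bounded uniformly in $\varepsilon$.

(2) \emph{The regularized problem.} Let $\cV\subset H$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\cG_1X\|_H$. The form $\langle\bK\cG_\varepsilon X,\cG_\varepsilon\tilde X\rangle$ is symmetric, coercive on $\cV$ and smooth in $t$. Consider \eqref{eff} with $\cG_\varepsilon$ in place of $\cG$. The Galerkin method \cite[Ch.~3, \S8]{LM}, applied also to the equations differentiated in $t$, gives a solution $X\in C^\infty([0,T_0];\cV)$ which vanishes to infinite order at $t=0$.

We claim that all iterated Lie derivatives $\cL^IX$ belong to $C^\infty([0,T_0];\cV)$. Let $\phi_\tau$ be a composition of flows of the fields $Z_i$, with small times $\tau=(\tau_1,\tau_2,\dots)$. It is a diffeomorphism of $\Ob$, and $d\circ\phi_\tau/d$ is smooth and positive. We have
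\begin{align*}
(\pd\cdot\phi_{\tau*}X)\circ\phi_\tau&=\pd\cdot X+X\cdot\pd\log\det\pd\phi_\tau,\\
(\phi_{\tau*}X\cdot\pd\log d)\circ\phi_\tau&=X\cdot\pd\log d+X\cdot\pd\log(d\circ\phi_\tau/d).
\end{align*}
So $(\cG_\varepsilon\phi_{\tau*}X)\circ\phi_\tau$ equals $\cG_1X$ times a matrix which is smooth in $\tau$ with values in $L^\infty$. Consequently $\phi_\tau$ preserves $\cV$, and the pulled-back forms are a family of coercive forms on $\cV$ which is smooth in $(t,\tau)$ in the operator norm.

Suppose that every $\pd_t^iX$ has $n$ spatial conormal derivatives in $C([0,T_0];H)$. This is true for $n=1$. Write the equation as $\cG_\varepsilon^*\bK\cG_\varepsilon X=g$, so that $g$ has the same property. The pull-back of $g$ and its time derivatives are $C^n$ in $\tau$ with values in $H$. By the Lax--Milgram theorem, $\phi_\tau^*X$ and its time derivatives are $C^n$ in $\tau$ with values in $\cV$. Thus $\cL^IX\in C^\infty([0,T_0];\cV)$ for $|I|\le n$. This gives $n+1$ conormal derivatives in $H$, and the claim follows by induction.

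(3) \emph{Uniform estimate.} Put $V=X_t$, $P=\bK\cG_\varepsilon X$ and $U=(V,P)$. Since $X$ is a component of $\bK^{-1}P$, the equation becomes
\[
\mathbf AU_t+\mathcal AU+\mathbf A_0U=(h,0),\qquad
\mathbf A=\begin{pmatrix}\bM&0\\0&\bK^{-1}\end{pmatrix},\quad
\mathcal A=\begin{pmatrix}0&\cG_\varepsilon^*\\-\cG_\varepsilon&0\end{pmatrix}.
\]
The entries of $\mathbf A_0$ are conormal coefficients or their time derivatives. Define
\[
\cZ=\operatorname{diag}(\cL_Z,-\tilde Z^*),\qquad \hat\cZ=\operatorname{diag}(-\cL_Z^*,\tilde Z),
\]
and let $\cZ=\hat\cZ=\pd_t$ for $Z=Z_0$. Both operators equal $Z$ plus a smooth matrix. By \eqref{comm}, $\hat\cZ\mathcal A-\mathcal A\cZ$ is a first order conormal operator.

Apply $\hat\cZ^I$ with $|I|\le m$, and set $U_I=\cZ^IU=(V_I,P_I)$. We obtain
\[
\mathbf A\pd_tU_I+\mathcal AU_I=R_I .
\]
Here $R_I$ is a sum of bounded multiples of conormal derivatives of $h$ of order at most $m$, and of terms $a'Z^{I'}U$ with $|I'|\le m$. In the latter, $a'$ is a derivative of order at most $m+1-|I'|$ of a conormal coefficient.

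By step (2), $V_I\in\cV$ and $P_I\in H$, and the equation gives $\cG_\varepsilon^*P_I\in H$. Since $C_c^\infty(\Omega)$ is dense in $\cV$, it follows that $\langle\mathcal AU_I,U_I\rangle=0$. Hence
\[
\frac{d}{dt}\langle\mathbf AU_I,U_I\rangle\le C\|U_I\|_H^2+2\|R_I\|_H\|U_I\|_H .
\]
We now use induction on $m$. The terms with $|I'|=m$ have bounded coefficients and are handled by Gronwall's lemma. The other terms are at most $C\Theta_{m/4}$, by the induction hypothesis and \eqref{rule}. So, uniformly in $\varepsilon$,
\begin{equation}\label{energy}
\sup_t\big(\|Z^IX\|_H+\|Z^Iy_1\|_H\big)\le C_I\Theta_{|I|/4}.
\end{equation}

(4) \emph{Passage to the limit.} In a boundary chart,
\[
d^{-1/2}y_1=x_3^{-\alpha}\pd_3(x_3^\alpha X^3)+O(|X|+|\pd_1X|+|\pd_2X|).
\]
For $w$ vanishing near $x_3=0$, Hardy's inequality states that
\[
\int_0^{\ell_0}x_3^{-\alpha-1}w^2\,dx_3\le\frac4{\alpha^2}\int_0^{\ell_0}x_3^{1-\alpha}(\pd_3w)^2\,dx_3 .
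\]
Taking $w=x_3^\alpha X^3$ and using density, we find on $\cV$
\[
\|y_2\|_H\le C\Big(\|y_1\|_H+\|X\|_H+\sum_{i\ge1}\|Z_iX\|_H\Big).
\]
Apply this to $\cL^IX$. Together with \eqref{energy}, it shows that all conormal derivatives of $y_2$, and hence of $d^{1/2}\pd\cdot X$, are bounded in $H$ uniformly in $\varepsilon$.

Sobolev's inequality on unit cubes in the variables $(x_1,x_2,\log x_3)$ gives
\[
|w|\le Cd^{-(\alpha+1)/2}\sum_{|I|\le2}\|Z^Iw\|_H .
\]
So \eqref{sup0} holds uniformly in $\varepsilon$. Inside $\Omega$ the fields $Z_i$ span all directions. A subsequence therefore converges in $C^\infty_{\rm loc}([0,T_0]\times\Omega)$ to the required solution.
\end{proof}

\subsubsection{The equations near the boundary}

Work in a boundary chart. Write $\xi=X^l\pd_l\eta$ in its coordinates, and put $X'=(X^1,X^2)$. Let $\cD^n$ denote any conormal operator of order at most $n$ whose coefficients are coefficients in the sense of \S3.1. They are smooth up to the boundary and do not involve $d^{1/2}$.

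\begin{lemma}\label{normalform}
If $L\xi=f$ and $\psi=d^{-\alpha-1}\dot q$, then
\begin{align}
\pd_3X^3&=\cD^0\psi+\cD^1X,\label{N1}\\
(x_3\pd_3+\alpha+1)\psi&=\cD^2X+\cD^0f,\label{N2}\\
X'_{tt}+\cD^0X'_t+\cD^0X'&=\cD^2X^3+x_3\cD^2X+\cD^0f .\label{N3}
\end{align}
\end{lemma}

\begin{proof}
We have $\nabla\cdot\xi=\pd_3X^3+\cD^1X$ and $(b\cdot\pd)\xi=\cD^1X$. Hence
\begin{equation}\label{psi}
\psi=-\big(\gamma\tilde p+d^jJ^{-2}|Fb|^2\big)\nabla\cdot\xi+\cD^1X .
\end{equation}
The factor in parentheses is positive, which proves \eqref{N1}.

Take the scalar product of \eqref{lin} with $\pd_i\eta$ and divide by $d^\alpha$. Since $2\sigma-\alpha=j+1$, the tension term is
\[
d^{-\alpha}(B\cdot\nabla)\dot B=x_3\big(\cD^1\pd_3X^3+\cD^2X\big)=\cD^2X^3+x_3\cD^2X .
\]
The pressure terms are
\begin{equation}\label{press}
d^{-\alpha}\Big(\pd_i\dot q-\sum_{l=1}^3\pd_iX^l\,\pd_lq+(\pd_3X^3+\cD^1X)\,\pd_iq\Big)+\cD^0X .
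\end{equation}
Here $d^{-\alpha}\pd_3q$ is a coefficient, and $d^{-\alpha}\pd_lq=x_3\pd_l\tilde q$ for $l=1,2$.

For $i=3$, the two terms $\pd_3X^3\,\pd_3q$ cancel. What remains of \eqref{press} is $(x_3\pd_3+\alpha+1)\psi+\cD^1X$. This gives \eqref{N2}.

For $i=1,2$, we have $d^{-\alpha}\pd_i\dot q=x_3\pd_i\psi$. By \eqref{psi}, the whole of \eqref{press} has the form $\cD^2X^3+x_3\cD^2X+\cD^0X$. The inertial term is
\[
\varrho J^{-1}\sum_{l=1}^3(\pd_i\eta\cdot\pd_l\eta)X^l_{tt}+\cD^0X_t+\cD^0X .
\]
Inverting the matrix $(\pd_i\eta\cdot\pd_l\eta)_{i,l\le2}$ gives \eqref{N3}.
\end{proof}

Equation \eqref{N3} plays the role of the vorticity equations in \cite{WY}. It is an ordinary differential equation in $t$, and $X'$ appears on its right side only with the factor $x_3$.

\subsubsection{Estimate of normal derivatives and proof of Theorem \ref{tame}}

Let $X$ be the solution from Lemma \ref{conormal}. By \eqref{sup0} and \eqref{psi}, we have $x_3^{\alpha+1}\psi=O(x_3^{\alpha/2})$, which tends to zero at the boundary. So \eqref{N2} integrates to
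\begin{equation}\label{avg}
\psi(x_3)=\int_0^1\tau^\alpha\,(\cD^2X+\cD^0f)(\tau x_3)\,d\tau .
\end{equation}
This average commutes with the conormal derivatives of the chart. It preserves a bound by $x_3^{-\kappa}$ when $\kappa<\alpha+1$. Applying $\pd_3^l$ only inserts the factor $\tau^l$.

(1) \emph{Removal of the weight.} Suppose that, for some $s$ and some non-integer $\kappa\in(0,\alpha+1)$,
\begin{equation}\label{Hk}
|Z^IX|\le C_I\,x_3^{-\kappa}\,\Theta_{|I|/4+s}\qquad\text{for all }I .
\end{equation}
By \eqref{sup0}, this holds with $s=1/2$ and any such $\kappa\ge(\alpha+1)/2$. From \eqref{avg}, \eqref{N1} and \eqref{rule},
\[
|Z^I\psi|+|Z^I\pd_3X^3|\le C_I\,x_3^{-\kappa}\,\Theta_{|I|/4+s+1/2}.
\]
Put $\kappa'=\max(\kappa-1,0)$. Integrating from $x_3=\ell_0$, we get
\[
|Z^IX^3|\le C_I\,x_3^{-\kappa'}\,\Theta_{|I|/4+s+1/2}.
\]
Hence $Z^I$ of the right side of \eqref{N3} is bounded by $C_Ix_3^{-\kappa'}\Theta_{|I|/4+s+1}$.

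Apply $Z^I$ to \eqref{N3} and use Gronwall's lemma at each fixed $x$. By induction on $|I|$ and \eqref{rule}, the same bound holds for $Z^IX'$ and $\pd_tZ^IX'$. Thus \eqref{Hk} holds with $(\kappa',s+1)$ in place of $(\kappa,s)$. After a number of steps depending only on $\alpha$, we reach $\kappa=0$.

(2) \emph{Normal derivatives.} We show that there is an integer $n\ge1$, depending only on $\alpha$, such that for all $l$ and $I$,
\begin{equation}\label{Hl}
|Z^I\pd_3^lX|\le C\,\Theta_{l+|I|/4+n},\qquad |Z^I\pd_3^lX^3|\le C\,\Theta_{l+|I|/4+n-1/2}.
\end{equation}
By step (1), we can choose $n$ so that this holds for $l=0$. Assume it for all orders up to $l$. Then \eqref{avg} and \eqref{rule} give
\[
|Z^I\pd_3^{l'}\psi|\le C\,\Theta_{l'+|I|/4+n+1/2}\qquad(l'\le l).
\]
Now \eqref{N1} gives the second inequality of \eqref{Hl} at order $l+1$.

Next apply $Z^I\pd_3^{l+1}$ to \eqref{N3}. The terms $\cD^2X^3$ and $\cD^0f$ contribute at most $C\Theta_{l+1+|I|/4+n}$. For the term $x_3\cD^2X$ we use
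\[
\pd_3^{l+1}(x_3w)=(x_3\pd_3+l+1)\,\pd_3^lw .
\]
It therefore involves at most $l$ normal derivatives of $X$, and contributes at most $C\Theta_{l+3/4+|I|/4+n}$. The commutators on the left side contain either fewer normal derivatives or fewer conormal derivatives of $(X',X'_t)$. Gronwall's lemma, \eqref{rule} and induction on $|I|$ give the first inequality of \eqref{Hl} at order $l+1$.

(3) Away from $\pd\Omega$, the estimate \eqref{sup0} already controls all derivatives. Hence $X\in\cX$, and $\xi=FX$ satisfies $\|\xi\|_m\le C_m\Theta_{m+n}$. This is \eqref{tameest} with $c=n+6$. \qed

\section{Iteration Scheme}

\subsection{The zero-order approximate solution}

The expression $\cN(\eta)-\eta_{tt}$ is smooth up to $\pd\Omega$ and contains no time derivative. So \eqref{main} determines every $\pd_t^i\eta|_{t=0}$ as an element of $C^\infty(\Ob)$, and no compatibility condition arises. By Borel's lemma there is a smooth $\eta^a$ with this Taylor series at $t=0$. Then $\cN(\eta^a)\in\cX$. Fix $T_0$ and $\delta_0$ as in \eqref{state}.

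Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<T<T_0$, put
\[
f^a=\chi(t/T)\,\cN(\eta^a),\qquad \cP(u)=\cN(\eta^a+u)-\cN(\eta^a)+f^a .
\]
Since $\cN(\eta^a)$ vanishes to infinite order at $t=0$, we have $\|f^a\|_m\to0$ as $T\to0$, for every $m$. If $u\in\cX$ solves $\cP(u)=0$ on $[0,T_0]$, then $\eta^a+u$ solves \eqref{main} on $[0,T]$.

Set $r=c+4$. For $u,u+w\in\cX$ in the ball $\|\cdot\|_r\le\delta_0$, and any $\xi\in\cX$, the estimate \eqref{moser} and Taylor's formula give
\begin{equation}\label{Pest}
\begin{gathered}
\|\cP(u)\|_m\le C_m(1+\|u\|_{m+4}),\qquad \|L_u\xi\|_c\le C\|\xi\|_r,\\
\|\cP(u+w)-\cP(u)-L_uw\|_c\le C\|w\|_r^2 .
\end{gathered}
\end{equation}
The constants do not depend on $T$.

\subsection{Description of the iteration}

Theorem \ref{tame} inverts the exact linearization at every nearby state. We can therefore use Moser's simple form of the scheme \cite{Mos,SR}. Let $\theta_0\ge2$ and $\theta_{n+1}=\theta_n^{3/2}$. Start from $u_0=0$. Given $u_n$, let $\xi_n$ be the solution from Theorem \ref{tame} of
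\begin{equation}\label{scheme}
L_{u_n}\xi_n=-\cP(u_n),\qquad\text{and set}\qquad u_{n+1}=u_n+S_{\theta_n}\xi_n .
\end{equation}
The new residual is the sum of a smoothing error and a quadratic error:
\begin{equation}\label{errors}
\cP(u_{n+1})=L_{u_n}(S_{\theta_n}\xi_n-\xi_n)+\big(\cP(u_{n+1})-\cP(u_n)-L_{u_n}S_{\theta_n}\xi_n\big).
\end{equation}

\section{Estimates of the Approximate Solutions and Convergence}

\subsection{Convergence of the iteration}

The inductive assumption is
\[
\|u_i\|_r\le\delta_0,\qquad \|\cP(u_i)\|_c\le\theta_i^{-4r-2}\qquad(0\le i\le n).\tag{$H_n$}
\]

\begin{lemma}\label{iter}
If $\theta_0$ is large, and $T$ is then chosen small, $(H_n)$ holds for all $n$. Moreover, for every $m$,
\begin{equation}\label{xin}
\|\xi_n\|_0\le C\theta_n^{-4r-2},\qquad \|\xi_n\|_m\le C_m\theta_n^{2r+1}.
\end{equation}
\end{lemma}

\begin{proof}
Assume $(H_n)$. The first inequality in \eqref{xin} follows from \eqref{tameest}. For $i\le n$, the estimates \eqref{tameest} and \eqref{Pest} give
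\[
\|\xi_i\|_m\le C_m(1+\|u_i\|_{m+r}).
\]
By \eqref{S},
\[
1+\|u_{i+1}\|_{m+r}\le C_m\theta_i^r\,(1+\|u_i\|_{m+r}).
\]
Now $\theta_0\cdots\theta_{n-1}\le\theta_n^2$. Also $C_m^n\le C_m'\theta_n$, with $C_m'$ independent of $n$ and of $\theta_0\ge2$. This proves the second inequality in \eqref{xin}.

Next, $\|S_{\theta_i}\xi_i\|_r\le C\theta_i^{-3r-2}$ for $i\le n$. Summing gives $\|u_{n+1}\|_r\le\delta_0$ when $\theta_0$ is large. Take $m=9r+5$. Then \eqref{errors}, \eqref{Pest} and \eqref{S} yield
\[
\|\cP(u_{n+1})\|_c\le C\theta_n^{r-m}\theta_n^{2r+1}+C\theta_n^{-6r-4}\le C\theta_n^{-1}\theta_{n+1}^{-4r-2}.
\]
So $(H_{n+1})$ holds for $\theta_0$ large, independently of $n$ and $T$. Finally, $(H_0)$ says that $\|f^a\|_c\le\theta_0^{-4r-2}$, which holds for small $T$.
\end{proof}

Interpolating in \eqref{xin} gives
\[
\|S_{\theta_n}\xi_n\|_m\le C_m\|\xi_n\|_0^{1/2}\|\xi_n\|_{2m}^{1/2}\le C_m\theta_n^{-r-1/2}
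\]
for every $m$. Hence $u_n$ converges in $C^\infty$ to some $u\in\cX$ with $\cP(u)=0$. This proves existence in Theorem \ref{thm1}.

\subsection{Uniqueness and end of the proof of Theorem \ref{thm1}}

We shall use the inequality
\begin{equation}\label{GN}
\|\xi\|_{C^2(\Ob)}\le C\|\xi\|_H^{2/3}\|\xi\|_{C^k(\Ob)}^{1/3},\qquad k\ge\alpha+9 .
\end{equation}
To prove it, note that for small $\ell$ every point of $\Ob$ is within distance $C\ell$ of a ball of radius $\ell$ on which $d\ge\ell$. Compare $\xi$ on that ball with its Taylor polynomial of degree $k-1$ at the point. This gives
\[
\|\xi\|_{C^2}\le C\big(\ell^{-(\alpha+7)/2}\|\xi\|_H+\ell^{k-2}\|\xi\|_{C^k}\big).
\]
Since $k-2\ge\alpha+7$, optimizing $\ell$ proves \eqref{GN}.

Let $\eta$ be the solution just constructed, and let $\eta+\xi$ be another solution of class $C^k$. Let $[0,t_0]$ be the largest interval on which $\xi=0$, and suppose $t_0<T$. For $t$ slightly larger than $t_0$, Taylor's formula and \eqref{GN} give
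\[
\|L\xi(t)\|_H\le C\|\xi(t)\|_{C^2}^2\le C\|\xi(t)\|_H .
\]
By \eqref{L2} and Gronwall's lemma, $\xi$ vanishes beyond $t_0$. This contradiction proves uniqueness.

Finally, let the data range over a compact set. Then $\varrho$ and $\varpi$ have uniform positive lower bounds, and so does $\mu_0|_{\pd\Omega}$ under (S1). Borel's construction can be carried out with uniform bounds. All constants in Sections 3--5 are therefore uniform. So $T$ is uniform, and the solutions form a bounded, hence precompact, subset of $C^\infty([0,T]\times\Ob)$. Continuous dependence follows from uniqueness. \qed

\section{Instability When the Criterion Fails}

We now prove Theorem \ref{thm2}. In this section $Q(\xi)$ is the quadratic form \eqref{Q} at the equilibrium $\eta=x$. We write $\|\cdot\|$ for the norm of $L^2(\Omega,\rho_0\,dx)$, which is equivalent to that of $H$.

\subsection{Displacements of negative energy}

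The displacements below are a localized version of those in \cite{New}.

\begin{lemma}\label{neg}
There is $c_0>0$ such that, for all small $\delta>0$, there exists $\zeta_\delta\in C_c^\infty(\Omega)$ with
\[
Q(\zeta_\delta)\le-2c_0^2\delta^{-1}\|\zeta_\delta\|^2,\qquad \|\zeta_\delta\|^2\simeq\delta^{\alpha+3},\qquad \|\zeta_\delta\|_{C^m}\le C_m\delta^{-m}.
\]
\end{lemma}

\begin{proof}
Choose Cartesian coordinates centred at a boundary point where $\mu_0<0$. Let $e_3$ be the inner normal there, and let $d^{j/2}b=b_*e_1$ at that point. Below, $\varpi$, $\tilde q$ and $\mu_0$ denote the values at the origin.

For $\zeta\in C_c^\infty(\{x_3>0\})$ put $\zeta_\delta(x)=\zeta(x/\delta)$. As $\delta\to0$, the quantity $\delta^{-\alpha-2}Q(\zeta_\delta)$ converges to
\begin{multline*}
Q_0(\zeta)=\int x_3^{\alpha+1}\Big(\gamma\varpi(\dv\zeta)^2+b_*^2|\pd_1\zeta-e_1\dv\zeta|^2\\
+2(\alpha+1)\tilde q\,\frac{\zeta^3}{x_3}\dv\zeta+\alpha(\alpha+1)\tilde q\Big(\frac{\zeta^3}{x_3}\Big)^2\Big)dx .
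\end{multline*}
It suffices to find $\zeta$ with $Q_0(\zeta)<0$. Take a nonzero $\phi\in C_c^\infty(\{x_3>0\})$, and put
\[
\kappa=\frac{(\alpha+1)\tilde q}{\gamma\varpi},\qquad
\zeta=\Big(-\frac{\kappa}{x_3}\pd_2\phi,\ -\pd_1\pd_3\phi,\ \pd_1\pd_2\phi\Big).
\]
Then $\dv\zeta=\pd_1\zeta^1=-\kappa\zeta^3/x_3$. Therefore
\[
Q_0(\zeta)=\kappa\mu_0\int x_3^{\alpha-1}(\pd_1\pd_2\phi)^2\,dx
+b_*^2\int x_3^{\alpha+1}\big((\pd_1^2\pd_2\phi)^2+(\pd_1^2\pd_3\phi)^2\big)\,dx .
\]
The first term is negative. If $\phi$ is replaced by $\phi(x_1/R,x_2,x_3)$, the first term is multiplied by $R^{-1}$ and the second by $R^{-3}$. So $Q_0(\zeta)<0$ for large $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We use logarithmic convexity, as in \cite{KP}; see \cite{LMP} for the related linear argument in MHD. Along a sequence $\delta=\delta_n\to0$, set
\[
\lambda=c_0\delta^{-1/2},\qquad \xi_n^0=e^{-\delta^{-1/4}}\zeta_\delta,\qquad \xi_n^1=\lambda\xi_n^0,\qquad t_n=\delta^{1/8}.
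\]
These data tend to zero in $C^\infty(\Ob)$.

Suppose that, for infinitely many $n$, there is a solution $\eta=x+\xi$ with $\|\xi\|_{C^k([0,t_n]\times\Ob)}\le M$. Constants below may depend on $M$, but not on $n$. Since $t_n\to0$, the norm $\|\xi(t)\|_{C^2(\Ob)}$ is small on $[0,t_n]$. Put $W(t)=\|\xi(t)\|^2$. Then $W$ is bounded, and \eqref{GN} gives
\begin{equation}\label{cubic}
\|\xi(t)\|_{C^2}^3\le CW(t).
\end{equation}

The energy
\[
E=\int_\Omega\Big(\frac12\rho_0|\eta_t|^2+\frac{p_0J^{1-\gamma}}{\gamma-1}+\frac{|(B_0\cdot\pd)\eta|^2}{2J}+\rho_0\Phi(\eta)\Big)dx
\]
is conserved, because the first variation of its potential part is $\rho_0(\cN(\eta)-\eta_{tt})$ and the boundary terms vanish. At the equilibrium this first variation is zero, and the second variation is $Q$ by \eqref{weak}. Let $E_*$ be the energy of the equilibrium. Taylor's formula and \eqref{cubic} give
\[
2(E-E_*)=\|\xi_t\|^2+Q(\xi)+O(W).
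\]
At $t=0$, Lemma \ref{neg} shows that the right side is at most $(C-\lambda^2)W(0)$. This is negative for large $n$. Hence
\begin{equation}\label{negE}
\|\xi_t\|^2+Q(\xi)\le CW\qquad\text{on }[0,t_n].
\end{equation}

The equation gives $L\xi=O(\|\xi\|_{C^2}^2)$. Pairing it with $\rho_0\xi$, and using \eqref{weak}, \eqref{cubic} and \eqref{negE}, we obtain
\[
W''=2\|\xi_t\|^2-2Q(\xi)+O(W)\ge4\|\xi_t\|^2-CW .
\]
Since $(W')^2\le4W\|\xi_t\|^2$, it follows that $(\log W)''\ge-C$ as long as $W>0$. Also $(\log W)'(0)=2\lambda$. So $W$ stays positive, and
\[
\log W(t_n)\ge\log W(0)+2\lambda t_n-Ct_n^2\ge2c_0\delta^{-3/8}-2\delta^{-1/4}-C|\log\delta| .
\]
The right side tends to $+\infty$, which contradicts the boundedness of $W$. \qed

\end{document}
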